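\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\title[Weitzenb\"ock derivations of arbitrary nilpotency]
{Sharp degree bounds for Weitzenb\"ock derivations of arbitrary nilpotency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13N15; 13A50}
\keywords{Algebra of constants; binary forms; degree bounds; polarization; perpetuants}

\begin{document}

\begin{abstract}
Let $\Delta$ be a Weitzenb\"ock derivation of a polynomial ring in characteristic $0$,
with any number of Jordan blocks, each of size at most $d+1$. We prove that the largest
degree that can be needed to generate the constants of such a derivation is
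$d\log_2d+O(d)$. If every block has size $d+1$, then degree $O(d)$ suffices.
In particular, the invariants and covariants of a binary form of degree $d$ are generated
in degree $O(d)$, which is optimal up to a constant factor. The classical bound, due to
Jordan, is $d^6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a field $K$ of characteristic zero and a polynomial ring $R$ over $K$ with its standard
grading. A \emph{Weitzenb\"ock derivation} of $R$ is a $K$-derivation $\Delta$ that restricts to a
nilpotent operator on $R_1$. Its kernel $R^\Delta$, the \emph{algebra of constants}, is finitely
generated \cite{We}. Roberts' isomorphism identifies $R^\Delta$ with the algebra of joint
covariants of a system of binary forms, one form of degree $e$ for each Jordan block of size $e+1$
\cite[Ch.~15]{P}.

Generators are known when the blocks are small. For blocks of size $2$ they were conjectured by
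Nowicki \cite{N}; see \cite{DM} for one of the proofs. Wehlau \cite{W} used polarization and
restitution to treat blocks of size at most $3$, and pointed out the difficulty of extending his
construction to larger blocks. Lercier and Olive \cite{LO} computed minimal generators for a single
block of size $10$ or $11$; they number $476$ and $510$.

For larger blocks the basic question is how high the degrees of the generators can be. Building on
Gordan's work \cite{G}, Jordan \cite{J} showed that degree $d^6$ suffices for blocks of size at most
$d+1$, however many there are. Modern accounts are in \cite{DK,KW}. We know of no better published
bound that is uniform in the number of blocks. Derksen \cite{D} gave polynomial bounds for general
reductive groups. Here we determine the maximal degree asymptotically, and we show that it is
linear in $d$ when there are no very small blocks.

Several ingredients are classical. The passage to multilinear constants is the one used in
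\cite{W}. Producing an invariant from two products of covariants of equal order is Gordan's idea,
and we combine it with Lambert's lemma on subset sums \cite{L}. Lemma~\ref{pair} plays the part of
Jordan's lemma on three symbolic letters. The lower bound comes from Stroh's description of
perpetuants \cite{KP}. Proposition~\ref{high}(1) is a variant of the bound of Grace and Young
\cite{GY} on the \emph{orders} of generators; see also \cite[\S2.1]{LO}. We prove each of these in the
form we need. The new steps are the bounds of Section~\ref{neg} and the determinantal arguments of
Section~\ref{det}.

\section{Main Theorem}

Let the Jordan blocks of $\Delta$ on $R_1$ have sizes $e_1+1,\dots,e_p+1$. The algebra $R^\Delta$
is multigraded by the degrees in the variables of the separate blocks. By a \emph{minimal generator}
we mean a multihomogeneous element of $R^\Delta_+$ that is not in $(R^\Delta_+)^2$. Let $\beta(d)$ be the
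supremum of the degrees of minimal generators, over all $p$ and all $\Delta$ with every $e_i\le d$.

\begin{theorem}[Main Theorem]\label{main}\
\begin{enumerate}
\item $\beta(d)=d\log_2d+O(d)$.
\item For each $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property.
If $d\ge2$ and every $e_i\le d$, then each minimal generator of $R^\Delta$ has total degree at most
$C_\varepsilon d$ in the variables of the blocks with $e_i\ge d^\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that the invariants and the covariants of any number of
binary forms of degree $d$ are generated in degree at most $Cd$. For $d\ge3$, the invariants of a
single form already require a generator of degree at least $d-1$.
\end{corollary}

Here is the plan of the proof. Polarization turns a minimal generator into an invariant tensor in
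which no proper set of factors contracts to a scalar, and we must bound the number of factors.
Once one factor is singled out, every other factor acquires a weight, called its top.
Sections~\ref{states}--\ref{neg} show that only a limited number of tops can be negative. It follows
that the large factors of a tensor can be eliminated at the cost of a limited number of small ones.
Section~\ref{det} shows that all but $O(d)$ factors can be merged, at most four at a time, into
factors of degree at most $d/32$. Together these give a recursion whose solution is linear in $d$.

Throughout, $G=\SL_2(K)$ and $V_e$ is the $G$-module of binary forms of degree $e$, so that
$\dim V_e=e+1$. All modules are finite dimensional. The letter $C$ denotes constants that depend at
most on $\varepsilon$ and may change from line to line.

\section{Polarization and Restitution}

Let $F\in\mathfrak{sl}_2$ be the lowering operator. We identify $V_e$ with $K[t]/(t^{e+1})$, where
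$F$ is multiplication by $t$ and the monomial $t^k$ has weight $e-2k$. Then
\[
V_{e_1}\otimes\dots\otimes V_{e_n}=K[t_1,\dots,t_n]/(t_1^{e_1+1},\dots,t_n^{e_n+1}),
\qquad F=t_1+\dots+t_n .
\]
A \emph{constant} on this space is a linear form that vanishes on the image of $F$. It has
\emph{weight} $J$ if it is supported on the vectors of weight $J$. A nonzero constant of weight $J$ is
a $G$-map to $V_J$ followed by the coefficient of $t^0$. In particular $J\ge0$, and the constants of
weight $0$ are the invariants. A constant is \emph{decomposable} if it is a sum of products of
constants on complementary nonempty sets of factors.

We may take $R$ to be the coordinate ring of $\bigoplus V_{e_i}$, with $\Delta$ induced by $F$. Full
polarization \cite[Ch.~3 \S2]{P} sends a multihomogeneous element of $R^\Delta$ to a constant, with one
factor $V_{e_i}$ for each unit of degree in the $i$th block. Restitution recovers the element and sends
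products to products. So a minimal generator gives rise to an indecomposable constant.

By a \emph{tensor} we mean a nonzero element $T\in(V_{e_1}\otimes\dots\otimes V_{e_n})^G$. We call the
factors \emph{letters}, and $e_i$ the \emph{order} of the $i$th letter. Write $V_S$ for the product of a
set $S$ of letters. A \emph{compound} of order $e$ on $S$ is a $G$-map $\theta:V_S\to V_e$ with
$\theta T\ne0$. Replacing $T$ by $\theta T$ is called \emph{merging}, and the compound is then regarded as
a letter of $\theta T$. A single letter is also a compound.

Let $\ord(S)$ be the least order of a compound on $S$, with $\ord(\emptyset)=0$. Since $T$ is invariant,
$S$ and its complement carry compounds of the same orders. We say that $T$ is \emph{primitive} if
$\ord(S)>0$ for every nonempty proper set $S$ of letters. Merging preserves primitivity.

\begin{lemma}\label{prim}
If $V_{e_1}\otimes\dots\otimes V_{e_n}$ carries an indecomposable constant of weight $J$, then there is a
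primitive tensor with letters of orders $e_1,\dots,e_n$ and $J$ further letters of order $1$. For
$d\ge1$, $\beta(d)$ is finite and equals the largest number of letters in a primitive tensor whose
orders are all at most $d$.
\end{lemma}

\begin{proof}
Choose a vector $u$ of weight $J$ that is killed by every decomposable constant but not by every
constant. Let $\ell\in V_1$ be a lowest weight vector, and let $T$ be the invariant component of
$u\otimes\ell^{\otimes J}$. For an invariant $\varphi$ we have $\varphi(T)=\varphi(u,\ell,\dots,\ell)$. The map
$\varphi\mapsto\varphi(\,\cdot\,,\ell,\dots,\ell)$ sends the invariants onto the constants of weight $J$. It sends
a product of two invariants to a decomposable constant, possibly zero. Hence $T$ is nonzero and is
killed by all such products, so it is primitive.

Conversely, an invariant that does not kill a primitive tensor is indecomposable as a constant,
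because weights are nonnegative. It is then a minimal generator for a derivation with one block for
each letter. Finiteness follows from Hilbert's finiteness theorem and Weyl's polarization theorem
\cite{Wy}, by which $e+1$ copies of each $V_e$ suffice.
\end{proof}

\begin{proposition}\label{lower}
We have $\beta(d)\ge d\log_2d-2d$. For $d\ge3$, the algebra $K[V_d]^G$ has a minimal generator of degree
at least $d-1$.
\end{proposition}

\begin{proof}
Let $n=\lfloor\log_2(d+1)\rfloor+1$, and put $t_S=\sum_{i\in S}t_i$. Let $u\in V_d^{\otimes n}$ be the product
of the $t_S$ over all nonempty $S\subseteq\{1,\dots,n-1\}$. Its degree is $2^{n-1}-1\le d$, so the relations
$t_i^{d+1}=0$ play no part, and $u$ is not in the image of $F$. For every nonempty proper subset $S$ of
$\{1,\dots,n\}$, either $t_S$ or $t_{S^c}$ divides $u$. So every decomposable constant kills $u$. The
weight of $u$ is at least $(n-2)d$, and Lemma~\ref{prim} gives the first claim.

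The form $x^d+xy^{d-1}$ has nonzero discriminant, so some minimal generator does not vanish on it. Its
two terms have weights $d$ and $-(d-2)$. That generator therefore has degree $a+b>0$ with
$ad=b(d-2)$, and this forces $a+b\ge d-1$.
\end{proof}

\section{Tensor Products of Jordan Matrices}

Recall that $V_a\otimes V_b=V_{|a-b|}\oplus V_{|a-b|+2}\oplus\dots\oplus V_{a+b}$. We need to know that certain
projections onto these summands do not vanish.

\begin{lemma}\label{cg}
Let $u\ne0$ be a vector of weight $w$ in $V_a\otimes V_b$, and put $e_0=\max(|w|,|a-b|)$.
\begin{enumerate}
\item If $u$ involves at most $q+1$ monomials, then it has a nonzero projection to some $V_e$ with
$e\le e_0+2q$.
\item If $u$ is a monomial, then its projection to $V_{a+b}$ is nonzero. For $e_0\le e<a+b$ with
$e\equiv e_0\pmod 2$, its projections to $V_e$ and $V_{e+2}$ are not both zero.
\end{enumerate}
\end{lemma}

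\begin{proof}
The projections to $V_{e_0},V_{e_0+2},\dots,V_{a+b}$ give a basis $\varphi_0,\dots,\varphi_n$ of the linear forms
on the weight space. The form $\varphi_n$ is multiplication of binary forms, so it is nonzero on every
monomial. The same holds for $\varphi_0$. Indeed, if $e_0=w$ it is proportional to
$t_1^it_2^k\mapsto(-1)^k$, and the case $e_0=-w$ is symmetric. If $e_0=|a-b|$, it lets one form act on the
other by differentiation.

Let $H$ be the weight operator of the first factor. It has distinct eigenvalues on the monomials of
weight $w$. It lies in a copy of $V_2$ in $\operatorname{End}(V_a\otimes V_b)$, so $\varphi_kH$ is a combination of
$\varphi_{k-1},\varphi_k,\varphi_{k+1}$. The forms $\varphi_0,\varphi_0H,\dots,\varphi_0H^n$ are independent. Hence
$\varphi_{k+1}$ does occur in $\varphi_kH$ for $k<n$, and $\varphi_0,\dots,\varphi_q$ span the forms $\varphi_0p(H)$ with
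$\deg p\le q$. Choosing $p$ to isolate one monomial of $u$ proves (1). If $u$ is a monomial and
$\varphi_k(u)=\varphi_{k+1}(u)=0$, then the three-term relation gives $\varphi_n(u)=0$, which is false.
\end{proof}

\begin{lemma}\label{triple}
Let $m\ge1$. The monomial of weights $(-m,-m)$ in $V_a\otimes V_a$ has a nonzero image under a $G$-map to
$V_{2m}$. If $c\le b\le a\le2c$, then the monomial of weights $(-m,-m,-m)$ in $V_a\otimes V_b\otimes V_c$ has a
nonzero image under a $G$-map to $V_{3m}$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{cg}(1) with $q=0$. For the second, $c+m$ is even and
$\max(2m,a-b)\le c+m\le a+b$. By Lemma~\ref{cg}(2), the product of the first two factors survives in $V_e$
for $e=c+m$ or $e=c+m+2$. Since $|e-c|\le3m$, Lemma~\ref{cg}(1) with $q=0$ finishes the proof.
\end{proof}

Write $\langle\ ,\ \rangle$ for the invariant pairing on $V_D$.

\begin{lemma}\label{comp}
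Let $V_u\subseteq\Hom(V_a,V_D)$ and $V_v\subseteq\Hom(V_b,V_D)$. Consider the $G$-map
$V_u\otimes V_v\to(V_a\otimes V_b)^*$ that sends $X\otimes Y$ to the form $f\otimes g\mapsto\langle Xf,Yg\rangle$.
It is nonzero on $V_{u+v}$ if $u+v\le a+b$. It is nonzero on $V_{v-u}$ if $v\ge u$ and $V_{v-u}$ occurs in
$V_a\otimes V_b$.
\end{lemma}

\begin{proof}
A highest weight vector of $V_k\subseteq\Hom(V_i,V_j)$ is $x^p\partial_y^q$, where $p+q=k$ and $q-p=i-j$. These
operators commute. Hence the composite of the highest weight vectors of $V_k\subseteq\Hom(V_i,V_j)$ and
$V_{k'}\subseteq\Hom(V_j,V_l)$ is nonzero when $k+k'\le i+l$. Using self-duality, apply this to
$V_a\to V_D\to V_b$ for the first claim. For the second, apply it to $V_b\to V_a\to V_D$ with
$(k,k')=(v-u,u)$, and pair the composite with $V_v$.
\end{proof}

\begin{lemma}[Lambert \cite{L}]\label{lam}
Given at least $B$ integers in $[1,A]$ and at least $A$ integers in $[1,B]$, some nonempty subfamilies of
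the two families have equal sums.
\end{lemma}

\begin{proof}
Start from $0$. Add an unused member of the first family when the running total is at most $0$, and
otherwise subtract an unused member of the second. The total stays in $(-B,A]$, which contains $B$
nonpositive and $A$ positive integers. So some total repeats before we need a member that is not
available.
\end{proof}

\section{States and Their Tops}\label{states}

For a graded $K[F]$-module $N$, with $F$ of degree $-2$, put $H_J(N)=N_J/FN_{J+2}$. For a $G$-module $M$,
let $M^+$ be its space of highest weight vectors. There are natural isomorphisms
$H_J(M)\cong M^+_J\cong(V_J\otimes M)^G$.

A \emph{state of weight $J$} is a nonzero element $\tau\in H_J(V_{e_1}\otimes\dots\otimes V_{e_n})$. Thus a tensor
with a distinguished letter of order $J$ is the same as a state of weight $J$ on the other letters.
Compounds and merging are defined for states as for tensors.

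\begin{lemma}\label{nf}
Let $M$ be a $G$-module. If all weights of $N$ are at most $J$, then the natural map
$\bigoplus_wN_w\otimes M^+_{J-w}\to H_J(N\otimes M)$ is bijective.
\end{lemma}

\begin{proof}
We may take $M=V_l=K[t]/(t^{l+1})$. Eliminating $t$ identifies $H_J(N\otimes M)$ with the part of
$N/F^{l+1}N$ of weight $J-l$. All weights of $F^{l+1}N$ are smaller than $J-l$.
\end{proof}

So if the orders in a set $S$ of letters add up to at most $J$, we can write $\tau$ uniquely as
$\sum u_i\otimes\chi_i$, where $\chi_i$ runs through a weight basis of $M^+$ and $M$ is the product of the other
letters. We call the weight vectors $u_i\in V_S$ the \emph{coefficients} of $\tau$ on $S$.

The \emph{top} of a letter of order $e\le J$ is the largest weight $m$ of a nonzero coefficient on that
letter. Its \emph{depth} is $(e-m)/2$. Let $V_e^{\le m}$ be the span of the monomials of weight at most $m$.
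Then $\tau$ lies in the subspace $H_J(V_e^{\le m}\otimes M)$. Extracting the monomial of weight $m$ is an
$F$-linear map $V_e^{\le m}\to K$, and it carries $\tau$ to a state in $H_{J-m}(M)$. We call this operation
\emph{removing} the letter. It commutes with merging other letters, and merging other letters cannot
raise a top.

The top, depth and removal of a compound refer to the merged state. A compound of order $e$ is
\emph{highest} if its top is $e$, and \emph{lowest} if its top is $-e$. A highest compound of order $e$ amounts
to a constant $\psi$ of weight $e$, on some of the letters, with $\psi\tau\ne0$. Its removal gives $\psi\tau$.
If several highest compounds are removed in succession, then the product of any nonempty subfamily of
them is a highest compound of the original state.

\begin{lemma}\label{box}
Let $A$ be a set of letters of order at most $b$, where $b\ge1$. Let $M$ be the product of the other
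letters, and put $B=\bigotimes_{i\in A}V_{e_i}^{\le m_i}$.
\begin{enumerate}
\item If $J\ge b$, then $H_J(B\otimes M)\to H_J(V_A\otimes M)$ is injective.
\item If $J\ge2b$ and each $i\in A$ has top at most $m_i$ in $\tau$, then $\tau\in H_J(B\otimes M)$. In this case
every compound on the letters of $M$ has order at least $J-\sum m_i$.
\item If $J\ge2b$ and $A$ contains all the letters, then some letter has positive top.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=(V_A/B)\otimes M$. Let $Q_i$ be obtained from $V_A\otimes M$ by replacing $V_{e_i}$ with
$V_{e_i}/V_{e_i}^{\le m_i}$, and let $Q_{ik}$ be obtained by doing this for two letters. The monomial bases
show that
\[
0\to Q\to\bigoplus_iQ_i\to\bigoplus_{i<k}Q_{ik}
\]
is exact. As a $K[F]$-module, $Q_i$ is a $G$-module with its grading raised by at most $b$. So the kernel
of $F$ on $Q_i$ has weights at most $b$. Likewise the kernel on $Q_{ik}$ has weights at most $2b$.

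For $J\ge b$, $F$ is therefore injective on $Q_{J+2}$, and the snake lemma gives (1). For $J\ge2b$ the
snake lemma shows in the same way that $H_J(Q)\to\bigoplus H_J(Q_i)$ is injective. Since $\tau$ maps to zero
in every $H_J(Q_i)$, it comes from $B\otimes M$. Finally $H_J(B\otimes V_l)=0$ if $l+\sum m_i<J$. This proves (2),
and the case $M=K$ gives (3).
\end{proof}

\begin{lemma}\label{pair}
Let $z,y$ be letters of orders $e_z,e_y$ in a state of weight $J\ge e_z+e_y$. Let $m_z$ be the top of $z$.
Suppose that $y$ has top $m'$ and depth $q'$, and that it has top $m$ and depth $q$ after $z$ is removed.
Then $m\le m'$, and there is a compound on $\{z,y\}$ of top at least $m_z+m$ and order at most
\[
\max(|m_z+m|,|e_z-e_y|)+m'-m .
\]
If $m_z+m\ge|e_z-e_y|$, then this compound has depth at most $q-q'$ and order at most $e_y+m_z$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the depth of $z$. By the naturality of Lemma~\ref{nf}, every coefficient on $\{z,y\}$ is
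divisible by $t_z^\kappa t_y^{q'}$, and removing $z$ extracts the terms whose degree in $t_z$ is $\kappa$. So
$q\ge q'$, and some coefficient $u$ contains $t_z^\kappa t_y^q$. This $u$ has weight $m_z+m$ and involves at
most $q-q'+1$ monomials. Apply Lemma~\ref{cg}(1), noting that $m'-m=2(q-q')$.
\end{proof}

Suppose $J\ge2b$. A \emph{run of weight $-m$} is a set $Z$ of letters of order at most $b$, each of top
$-m<0$, which can all be removed in succession at weight $-m$. By Lemma~\ref{box}, the result is obtained
by extracting the top monomial of $B=\bigotimes_ZV_{e_i}^{\le-m}$. In particular, the order of the removals
does not matter.

Now let $S\subseteq Z$, and let $\theta:V_S\to V_e$ be a $G$-map with $e\le J$ that does not kill the monomial of
weights $(-m,\dots,-m)$. Then $\theta$ is a compound of top $-m|S|$, and removing it has the same effect as
removing the letters of $S$, up to a nonzero scalar. We shall apply this to multiplication of forms, and
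to the maps of Lemma~\ref{triple}, which give lowest compounds.

\section{Highest Compounds}

In this section every state has letters of order at most $d$. Put
\[
r=\lfloor\log_2(3d)\rfloor+1,\qquad \lambda=(r+48)d=d\log_2d+O(d).
\]

\begin{lemma}\label{good}
Let $1\le w\le3d$. Every state of weight $J\ge24d$ has a compound of top at least $w$ and order at most
$d+8w/3$.
\end{lemma}

\begin{proof}
Suppose not. Call a compound of order $e\le d+8w/3$ and top $m$ \emph{good} if $m>0$ and $e\le d+4m/3$. A
letter of positive top is good, and such a letter exists by Lemma~\ref{box}(3). Remove a good compound of
largest top $m_1$, then a good compound of largest top $m_2$ from the resulting state, and so on. As long as
the weight is at least $2(d+8w/3)$, Lemma~\ref{pair} applies, tops do not rise, and every $m_i<w$.

The second compound was already good before the first was removed, so its top then was at most $m_1$.
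Suppose $m_2\ge m_1/2$. The two orders lie between $m_2$ and $d+4m_1/3$. So Lemma~\ref{pair} gives a compound
of top at least $m_1+m_2$ and order at most
\[
\max\bigl(2m_1,\ d+\tfrac43m_1+m_1-2m_2\bigr)\le d+\tfrac43(m_1+m_2).
\]
This compound is good, contrary to the choice of $m_1$. Hence $m_2<m_1/2$, and likewise $m_{i+1}<m_i/2$ for
all $i$. The weight thus stays above $24d-2w\ge2(d+8w/3)$ and the process never stops. This is impossible
for positive integers $m_i$.
\end{proof}

\begin{proposition}\label{high}
Let $\tau$ be a state of weight $J$.
\begin{enumerate}
\item If $J\ge\lambda$, then $\tau$ has a highest compound with order in $[3d,\lambda]$.
\item Let $k\ge1$ and $n=k\lceil(3d)^{1/k}\rceil$. If $J\ge(9n+24)d$, then $\tau$ has a highest compound with
order in $[3d,9(k+1)d]$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1) take $n=k=r$. Put $w_i=\min(2^i,3d)$. By Lemma~\ref{good}, remove in succession compounds
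$z_1,\dots,z_n$, where $z_i$ has top at least $w_i$ and order at most $d+8w_i/3\le9d$. In case (1) these orders
add up to at most $(r+24)d$. In both cases the weight stays at least $24d$. Let $\tau_i$ be the state after
$i$ removals, and $J_i$ its weight. Lemma~\ref{good} with $w=3d$ gives a compound of $\tau_n$ with order at most
$9d$, top at least $3d$ and hence depth at most $3d$.

Put $\Phi(i,j)=\sum_{l\le j}\binom il$, so that $\Phi(n,k)>3d$ in both cases. Suppose that $\tau_i$, with $i\ge1$, has
a compound $y$ of order $e_y\le J_i-9d$, top $m\ge3d$ and depth $q\le3d$, where $q<\Phi(i,j)$. Then $q\le w_i$. So
$z=z_i$ satisfies
\[
e_z+m_z\ge2q,\qquad e_z-m_z\le6d\le e_y+m .
\]
These two inequalities say that $m_z+m\ge|e_z-e_y|$. By Lemma~\ref{pair}, in $\tau_{i-1}$ the compound $y$ has
depth at most $q'$ and a compound on $\{z,y\}$ has depth at most $q-q'$, for some $0\le q'\le q$. Since
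$\Phi(i,j)=\Phi(i-1,j)+\Phi(i-1,j-1)$, either $q'<\Phi(i-1,j)$ or $q-q'<\Phi(i-1,j-1)$.

In the first case keep $y$. In the second, replace it by the new compound and lower $j$ by one. The top does
not fall, and the order rises by at most $m_z=J_{i-1}-J_i$, so the step can be repeated. We reach a compound of
$\tau_0=\tau$ of depth $0$. Its order is at least $3d$, and is at most $9d$ plus the orders of at most $k$ of the
$z_i$.
\end{proof}

The factor $\log_2d$ in (1) cannot be avoided in general, by the proof of Proposition~\ref{lower}. It does
disappear in the presence of a long run of letters whose orders are much larger than their weight.

\begin{lemma}\label{string}
Suppose that a state of weight $J\ge24d$ has a run $Z$ of weight $-m$, whose letters have order at least $s$.
Assume $16rm\le s$ and $|Z|\ge8rd/s$. Then there is a highest compound with order in $[1,9d]$ after whose
removal all but at most $8rd/s$ letters of $Z$ still form a run of weight $-m$.
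\end{lemma}

\begin{proof}
Remove all of $Z$. By Lemma~\ref{good}, the resulting state has a compound $y$ of order at most $9d$, top at
least $3d$ and depth at most $3d$. We perform the following step $r$ times.

Let the current $y$ have order $e_y\le9d$, top $m_y\ge2d$ and depth $q\le3d$. Put back some removed letters of
$Z$ whose total order $e_z$ lies in $[2q+d/2,\,2q+3d/2)$, and multiply them into a compound $z$. This uses at
most $8d/s$ letters, so the top of $z$ satisfies $-d/(2r)\le m_z<0$. Therefore
\[
e_z+m_z\ge2q,\qquad e_z-m_z\le2q+2d\le e_y+m_y ,
\]
and the last part of Lemma~\ref{pair} applies. Either $y$ or a compound on $\{z,y\}$ now has depth at most
$q/2$. Take it as the new $y$. Its order is at most $9d$, and its top is at least $m_y-d/(2r)$.

After $r$ steps $y$ has depth $0$ and top at least $2d$, so it is given by a constant $\psi$. Let $Z'$ be the set
of letters that were never put back. On $H_J(\bigotimes_{Z'}V_{e_i}^{\le-m}\otimes M)$, applying $\psi$ commutes with
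extracting the top monomial of $Z'$, and doing both to our state gives a nonzero result. By
Lemma~\ref{box}(1), $\psi$ is a highest compound of the original state, and $Z'$ is a run after its removal.
\end{proof}

\section{Letters with Negative Top}\label{neg}

Say that a state \emph{avoids} a finite set $\Sigma$ of nonnegative integers if it has no highest compound with
order in $\Sigma$. A state obtained by distinguishing a letter of a primitive tensor avoids $\{0\}$.

\begin{lemma}\label{avoid}
Let $\tau$ have weight $J$ and avoid $\Sigma$. Let $\tau'$ be obtained by removing a compound of order
$e\le J-\max\Sigma$. Then $\tau'$ avoids $\Sigma$. If the compound is lowest, then $\tau'$ also avoids $\Sigma+e$.
\end{lemma}

\begin{proof}
Merge the compound, and let $m$ be its top. Suppose $\psi\tau'\ne0$ for a constant $\psi$ of weight
$\sigma\in\Sigma$ on other letters. Then $\psi\tau$ is nonzero in $H_{J-\sigma}(V_e^{\le m}\otimes M)$, where $M$ is the
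product of the letters that remain. This space embeds in $H_{J-\sigma}(V_e\otimes M)$ because $J-\sigma\ge e$. So
$\tau$ does not avoid $\sigma$.

Now let $m=-e$, and suppose $\psi\tau'\ne0$ for a constant $\psi$ of weight $\sigma+e$. Compose the $G$-map to
$V_{\sigma+e}$ that defines $\psi$ with the projection $V_{\sigma+e}\otimes V_e\to V_\sigma$. By Lemma~\ref{cg}(1), this
projection is nonzero on the monomial of weights $(\sigma+e,-e)$. We obtain a constant of weight $\sigma$ that
carries $\tau$ to a nonzero multiple of $\psi\tau'$. So $\sigma\notin\Sigma$.
\end{proof}

\begin{proposition}\label{null}
Let $\tau$ be a state that avoids $\{0\}$, whose letters have order at most $d$. Let $P$ be a set of letters
of negative top and of order at most $b$, where $1\le b\le d$, and suppose that $\tau$ has weight $J\ge2b$.
\begin{enumerate}
\item If $b\le d^{1/4}$, then $|P|\le\lambda+13d$.
\item If all letters of $P$ have order at least $s\ge d^\varepsilon$, and $d$ is large in terms of
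$\varepsilon$, then $|P|\le Cd$.
\end{enumerate}
\end{proposition}

\begin{proof}
Remove the letters of $P$ one at a time, always choosing one of largest top. By Lemma~\ref{pair}, the
successive tops are $-w_1,-w_2,\dots$ with $1\le w_1\le w_2\le\dots\le b$. After $3d$ removals the weight is at
least $3d$. From then on, a stretch on which $w_i$ is constant is a run in the state at its start.

Within such runs we may group letters into lowest pairs and triples by Lemma~\ref{triple}. This changes the
later states only by scalars. By Lemma~\ref{avoid}, the later states avoid all subset sums of the orders of
these lowest compounds. The hypothesis of that lemma holds throughout, because the weight always exceeds the
total of those orders by at least $3d$.

(1) Suppose $|P|>\lambda+13d$, and remove all of $P$. Sort the letters after the first $3d$ by their order and
their value $w_i$. There are at most $b^2$ types. Call a type \emph{large} if it has at least $2b^2+2$ letters,
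and let $m$ be the least value of $w_i$ on a large type. Reserve $2b^2+2$ letters of one large type with
$w_i=m$. Cut the other letters of each large type into packets of $2m$ letters, as far as possible.

At most $8b^4\le8d$ of the sorted letters lie outside the packets. The sum of the $w_i$ over one packet is a
multiple of $m$ and is at most $2b^2$. The sum over all packets is at least $m\lambda$. Hence each multiple of $m$
in $[2m,m\lambda]$ is the sum of the $w_i$ over some packets and between $2$ and $2b^2+2$ reserved letters. Such a
collection can be grouped into lowest pairs and at most one lowest triple. So the final state avoids every
multiple of $m$ in $[2m,m\lambda]$.

That state has weight at least $m\lambda$. By Proposition~\ref{high}(1), we can remove from it $m$ highest
compounds in succession, with orders in $[3d,\lambda]$. Some nonempty subfamily has total order divisible by $m$.
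Its product is a highest compound of an order that the state avoids, a contradiction.

(2) Put $k=\lceil3/\varepsilon\rceil$ and $L=9(k+1)d$. Let $n_0=Ad$, where the integer $A$ is large in terms of
$\varepsilon$. Suppose $|P|\ge5n_0$. Divide the first $5n_0$ removals into five stages of length $n_0$, and put
$w=w_{2n_0}$.

In the second stage, group each run into lowest triples. The orders in a run of weight $-m$ lie in $[m,d]$, so
Lemma~\ref{triple} leaves at most $2(\log_2(d/m)+1)$ of its letters ungrouped. The sum of this quantity over
$m\le d$ is at most $5d$. We therefore obtain at least $L$ lowest compounds, of orders at most $3w$. After the
third stage the weight is at least $n_0w$.

By Lemma~\ref{lam}, we reach a contradiction if some later state allows $3w$ highest compounds with orders in
$[1,L]$ to be removed in succession. There are two cases.

Suppose $w_{4n_0}\ge s^{1/3}$. After the fifth stage the weight is at least $n_0(w+s^{1/3})$. Since
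$(3d)^{1/k}\le3s^{1/3}$, this exceeds $3wL+(9k\lceil(3d)^{1/k}\rceil+24)d$. So Proposition~\ref{high}(2) can be applied
$3w$ times.

Suppose instead $w_{4n_0}<s^{1/3}$. Then the fourth stage contains a run of at least $n_0s^{-1/3}$ letters, of
weight $-m$ with $w\le m<s^{1/3}$. Stop at the start of this run. For large $d$ we have
\[
16rm\le s,\qquad 3w\cdot8rd/s\le n_0s^{-1/3},\qquad n_0w\ge3w\cdot9d+24d .
\]
So Lemma~\ref{string} can be applied $3w$ times.
\end{proof}

\begin{proposition}\label{absorb}
Let $T$ be a primitive tensor whose letters have order at most $d$, and let $P$ be a set of letters of order at
most $b$, where $1\le b\le d$. Suppose that the conditions of Proposition~\ref{null}(1) or (2) hold for these
orders, and let $k_0$ be the resulting integer bound. Then there is $P_1\subseteq P$ with
\[
|P\setminus P_1|\le k_0+1\quad\text{and}\quad\ord(P_1)<2b .
\]
In particular, $P_1$ is empty or is a set of letters of a primitive tensor whose orders are all at most $2b$.
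\end{proposition}

\begin{proof}
Among the subsets $P_1\subseteq P$ that omit at most $k_0+1$ letters, choose one with $J=\ord(P_1)$ least, and
subject to this with $P_1$ largest. Suppose $J\ge2b$.

Merge the complement of $P_1$ into a letter of order $J$. This gives a state of weight $J$ on $P_1$. By
Lemma~\ref{box}(3), some $i\in P_1$ has top $m>0$, and so $\ord(P_1\setminus\{i\})\le J-m<J$. By minimality,
$|P\setminus P_1|=k_0+1$.

Now merge $P_1$ itself into a letter of order $J$. This gives a state on the complement that avoids $\{0\}$. If
some $i\in P\setminus P_1$ had top $m\ge0$, then $\ord(P_1\cup\{i\})\le J-m\le J$, contrary to the choice of $P_1$. So
$k_0+1$ letters of $P$ have negative top, which contradicts Proposition~\ref{null}.

For the last assertion, merge the complement of $P_1$, if it is nonempty, into a letter of order $\ord(P_1)$.
\end{proof}

\section{Two Determinantal Arguments}\label{det}

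In this section $d$ is large, and we put
\[
h=d/32,\qquad \nu=\lceil h/10\rceil,\qquad c=700 .
\]
Thus $\nu c\ge2d+2$. A \emph{class} is a set of letters whose orders lie in $[D,D+h/8]$ and are congruent to $D$
modulo $2$, for some integer $D$ with $h<D\le2d$.

Let $f_\alpha,g_\alpha$ be vector variables in distinct letters of a class, where $\alpha$ takes at least $2d+2$
values. Let $X_\alpha$ and $Y_\alpha$ be linear maps from those letters to $V_D$. Since $\dim V_D\le2d+1$,
\begin{equation}\label{gram}
\sum_\sigma\operatorname{sgn}(\sigma)\prod_\alpha\langle X_\alpha f_\alpha,\,Y_{\sigma(\alpha)}g_{\sigma(\alpha)}\rangle=0 .
\end{equation}
Both of our arguments choose the operators so that most terms of \eqref{gram} kill a given tensor.

A \emph{coordinate} of type $(k,\mu)$ on a pair of letters is a linear form of weight $\mu$ in the summand $V_k$ of
the dual of their product. Types are ordered lexicographically. If $X\in V_u$ and $Y\in V_v$ are weight vectors,
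as in Lemma~\ref{comp}, then $\langle Xf,Yg\rangle$ is a combination of coordinates with $|v-u|\le k\le u+v$. Their
weight is the sum of the weights of $X$ and $Y$.

The first argument lets us trade very small compounds for moderately small ones.

\begin{lemma}\label{gap}
Let $s\le h/16$. Suppose that $2n$ letters of a class can be merged in pairs into $n$ compounds of order at most
$h$. Then this can be done so that at most $2d+1$ of the compounds have order less than $s$.
\end{lemma}

\begin{proof}
Consider sequences of $n$ coordinates of order at most $h$, on disjoint pairs of these letters, whose product
does not kill the tensor. Choose one whose sequence of types $(k_\alpha,\mu_\alpha)$ is lexicographically largest.
The types are then nonincreasing. Suppose that $k_\alpha<s$ for the last $2d+2$ pairs $(f_\alpha,g_\alpha)$.

For these $\alpha$, choose a strictly increasing sequence of pairs of even integers $(v_\alpha,\rho_\alpha)$ with
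$h/4\le v_\alpha\le h/2$ and $|\rho_\alpha|\le h/8$. This is possible for large $d$. Let $Y_\alpha\in V_{v_\alpha}$ have weight
$\rho_\alpha$, and let $X_\alpha\in V_{v_\alpha-k_\alpha}$ have weight $\mu_\alpha-\rho_\alpha$. These operators exist because
$v_\alpha-k_\alpha\ge3h/16\ge\max(h/8,|\mu_\alpha-\rho_\alpha|)$.

Every coordinate occurring in $\langle X_\alpha f_\alpha,Y_\beta g_\beta\rangle$ has order at most $h$ and type at least
\[
(k_\alpha+v_\beta-v_\alpha,\ \mu_\alpha+\rho_\beta-\rho_\alpha).
\]
For $\beta>\alpha$ this exceeds $(k_\alpha,\mu_\alpha)$. For $\beta=\alpha$ the coordinate of type $(k_\alpha,\mu_\alpha)$ does
occur, by Lemmas~\ref{comp} and~\ref{cg}(1).

Multiply \eqref{gram} by the coordinates of the earlier pairs and expand. If $\sigma\ne1$, then the first $\alpha$
moved by $\sigma$ has $\sigma(\alpha)>\alpha$. So apart from a nonzero multiple of the chosen product, every term has a
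lexicographically larger sequence of types and kills the tensor. Hence the chosen product kills it too, a
contradiction.
\end{proof}

For two letters $\alpha,\beta$ of orders $a,b$, let $\Omega_{\alpha\beta}:V_a\otimes V_b\to V_{a-1}\otimes V_{b-1}$ be Cayley's
operator. If forms are viewed as symmetric tensors, it contracts one slot of $\alpha$ with one slot of $\beta$. These
operators commute. For $k\le\min(a,b)$, the kernel of $\Omega_{\alpha\beta}^k$ is the sum of the summands $V_{a+b-2i}$ with
$i<k$. If the dual of each letter is written as polynomials in a variable $z_\alpha$, then $\Omega_{\alpha\beta}$ is dual to
multiplication by $z_\alpha-z_\beta$.

\begin{lemma}\label{clique}
Merge all letters of a class, except possibly one, into a sequence of pairs whose sequence of orders
$(j_1,j_2,\dots)$ is lexicographically smallest. Let $T'$ be the resulting tensor. Let $I_1,\dots,I_\nu$ be sets of $c$
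indices $\alpha$ with $j_\alpha>h$, such that each member of $I_i$ precedes each member of $I_{i+1}$. Then
\begin{equation}\label{cl}
\prod_{i=1}^\nu\ \prod_{\substack{\alpha,\beta\in I_i\\ \alpha<\beta}}\Omega_{\alpha\beta}\,T'=0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\nu$ strictly decreasing even integers in $[h/4,h/2]$, and let $v_\alpha$ be the $i$th of them for
$\alpha\in I_i$. Put $u_\alpha=j_\alpha-v_\alpha$. Then $V_{u_\alpha}$ and $V_{v_\alpha}$ occur among the operators from the two
letters of the pair $\alpha$ to $V_D$, and $u_\alpha,v_\alpha\ge c$. Take $X_\alpha\in V_{u_\alpha}$ and $Y_\alpha\in V_{v_\alpha}$ in
\eqref{gram}. Multiply by arbitrary coordinates of order $j_\alpha$ on the other pairs and by an arbitrary linear form
on the remaining letters, and evaluate on the tensor.

The factor with indices $(\alpha,\beta)$ involves orders at most $j_\alpha+v_\beta-v_\alpha$. For $\alpha\in I_1$ this is at most
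$j_\alpha$, with equality only if $\beta\in I_1$. By minimality, a term survives only if $\sigma$ preserves $I_1$ and each of
these factors contributes its component of order $j_\alpha$. The same argument then applies to $I_2,I_3,\dots$ in turn.
In a surviving term, the factor indexed by $\alpha$ is a scalar times the form on $V_{j_\alpha}$ given by the product
$X_\alpha Y_{\sigma(\alpha)}$.

Write $X_\alpha$ as a polynomial in $z_\alpha$ and $Y_\beta$ as a polynomial in $y_\beta$. By linearity we obtain
\[
\sum_\sigma c_\sigma\,T_\sigma\bigl(\Psi|_{y_{\sigma(\alpha)}=z_\alpha}\bigr)=0
\]
for every polynomial $\Psi(z,y)$ of degree at most $u_\alpha$ in $z_\alpha$ and at most $v_\beta$ in $y_\beta$. Here $\sigma$ runs
over the permutations preserving each $I_i$, and $T_\sigma$ is the linear form obtained by merging each $f_\alpha$ with
$g_{\sigma(\alpha)}$ at order $j_\alpha$. By Lemma~\ref{comp}, $c_1\ne0$.

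Take $\Psi$ to be a multiple of $\prod(z_\alpha-y_\beta)$, the product being over all $\alpha<\beta$ in the same $I_i$. Each
$\sigma\ne1$ has $\sigma(\alpha)>\alpha$ for some $\alpha$, so its term vanishes. For $\sigma=1$, the specializations of these
$\Psi$ span all multiples of $\prod(z_\alpha-z_\beta)$ of degree at most $j_\alpha$ in each $z_\alpha$. This proves \eqref{cl}.
\end{proof}

\begin{lemma}\label{left}
Let $T'$ be a primitive tensor whose letters have order at most $2d$. Let $A$ be an ordered class of letters such
that \eqref{cl} holds for all successive $c$-element subsets $I_1,\dots,I_\nu$ of $A$. If no two letters of $A$ carry a
compound of order at most $h$, then $|A|\le Cd$.
\end{lemma}

\begin{proof}
Let the orders in $A$ lie in $[j,j+h/8]$, where $j>h$ is an integer. Cut $A$ into \emph{windows} of $100c$ consecutive
letters, ignoring a remainder. For each window in turn, choose a maximal simple graph on it such that applying
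$\Omega_{\alpha\beta}$ for all its edges leaves the tensor nonzero. Let $T''$ be the final tensor. The letters in the
windows now have orders in $[3j/4,5j/4]$.

By \eqref{cl}, fewer than $\nu$ of the graphs contain a clique of size $c$. Call the other windows \emph{regular}, and
let $p$ be their number. It suffices to prove $p\le Cd$, and we may assume $p\ge1$.

Within a window, write $\alpha\sim\beta$ if $\alpha=\beta$ or $\Omega_{\alpha\beta}T''=0$. The latter condition says that $T''$ is
symmetric in all the slots of $\alpha$ and $\beta$, so $\sim$ is an equivalence relation. Inequivalent letters are joined
by an edge, by maximality. Thus a regular window has fewer than $c$ equivalence classes. Equivalent letters can be
multiplied together without losing any part of $T''$.

In one regular window, multiply $14$ equivalent letters into a distinguished letter, of order $J\ge10j$. In every
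regular window, multiply the remaining letters in equivalent quadruples as far as possible. Each such window then
has at least $24c$ quadruples and at most $3c$ single letters. We regard the result as a state of weight $J$.

Let a quadruple have order $E\in[3j,5j]$ and top $m$. Together with the distinguished letter it carries a compound of
order $J-m=J+E-2k$, where $k=(E+m)/2$. Suppose $k\ge j-100c$. By symmetry, $\Omega_{\alpha\beta}^{\,j-100c}T''\ne0$ for $\alpha$
among the $14$ letters and $\beta$ in the quadruple. The same then holds for $T'$. So $\{\alpha,\beta\}$ carries a compound
of $T'$ of order at most $h/4+200c\le h$, contrary to hypothesis. Hence $m<2j-E\le-j$.

The tops in each regular window therefore add up to at most $-24cj+\frac{15}4cj\le-20cj$. By Lemma~\ref{box}(2), the
union $U$ of the regular windows satisfies
\begin{equation}\label{big}
\ord(U)\ge20cjp
\end{equation}
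in $T''$. Merge each window of $T''$ into a single letter, of order at most $d^*=200cd$. This preserves \eqref{big}.
The result is also obtained from $T'$ by merging the windows, so it is primitive.

Apply Proposition~\ref{absorb} with $d^*$ in place of both $d$ and $b$, taking $P$ to be the set of regular windows of
order at least $h$. Proposition~\ref{null}(2) applies because $h\ge(d^*)^{1/2}$. Adding a letter to a set raises $\ord$
by at most the order of that letter. Hence
\[
\ord(U)\le2d^*+(Cd^*+1)d^*+ph .
\]
Comparing with \eqref{big}, and using $j>h=d/32$, we get $p\le Cd$.
\end{proof}

\section{Proof of the Main Theorem}

We may assume $0<\varepsilon\le1/8$. Fix an integer $s$ that is large in terms of $\varepsilon$. Let $g(d)$ be the largest
number of letters of order at least $s$ in a primitive tensor whose orders are all at most $d$.

\begin{proposition}\label{rec}
If $512s\le d\le s^{1/\varepsilon}$, then $g(d)\le Cd+4g(\lfloor d/16\rfloor)$.
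\end{proposition}

\begin{proof}
Take a primitive tensor that attains $g(d)$, and put $h=d/32$. Divide its letters of order greater than $h$ into a
bounded number of classes. Merge each class in turn into pairs, as in Lemma~\ref{clique}.

The resulting pairs of order greater than $h$ have even orders, at most $2d$. Divide those coming from each original
class into a bounded number of new classes. In each new class, merge two members into a compound of order at most
$h$ for as long as this is possible. Relation \eqref{cl} is unaffected by merging other letters. So Lemma~\ref{left}
shows that at most $Cd$ members of each new class remain unmerged.

Next apply Lemma~\ref{gap} to each class, original or new, to rearrange the compounds of order at most $h$ that were
formed in it. After this, all but $Cd$ of them have order at least $s$.

We now have a primitive tensor whose orders are at most $2d$. Let $P$ be its set of letters with order in $[s,h]$.
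Each is made from at most four original letters, and all but $Cd$ of the original letters of order at least $s$ are
used. Hence $g(d)\le4|P|+Cd$.

Finally apply Proposition~\ref{absorb} with $2d$ in place of $d$ and $b=h$. Proposition~\ref{null}(2) applies because
$s\ge(2d)^{\varepsilon/2}$. We obtain $|P|\le Cd+g(\lfloor2h\rfloor)$.
\end{proof}

Now let $d$ be large and put $s=\lceil d^\varepsilon\rceil$. Iterate Proposition~\ref{rec} until the argument of $g$ falls below
$512s$. If this takes $i$ steps, then $16^i\le d$, so $4^i\le d^{1/2}$. The linear terms form a geometric series with
ratio $1/4$. Therefore
\begin{equation}\label{large}
g(d)\le Cd+d^{1/2}\beta(512s).
\end{equation}
The letters of order less than $s$ have order at most $d^{1/4}$. By Propositions~\ref{absorb} and~\ref{null}(1), a
primitive tensor has at most $\lambda+13d+1+\beta(2s)$ of them. Taking $\varepsilon=1/8$, we find
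\begin{equation}\label{total}
\beta(d)\le d\log_2d+Cd+2d^{1/2}\beta\bigl(512\lceil d^{1/8}\rceil\bigr)
\end{equation}
for all large $d$.

Each $\beta(d)$ is finite, so induction on $d$ in \eqref{total} gives $\beta(d)=O(d^2)$. The last terms of \eqref{large} and
\eqref{total} are consequently $O(d^{3/4})$. Thus $\beta(d)\le d\log_2d+Cd$, and Proposition~\ref{lower} completes the proof
of Theorem~\ref{main}(1).

We also have $g(d)\le Cd$. By Lemma~\ref{prim}, this proves Theorem~\ref{main}(2) for large $d$. The remaining values of
$d$ are covered by enlarging $C_\varepsilon$.

Corollary~\ref{cor} follows from Theorem~\ref{main}(2), Roberts' isomorphism and Proposition~\ref{lower}. Indeed, the
invariants are the constants of weight $0$, so they are generated by the generators of $R^\Delta$ of weight $0$. \qed

\section{Remaining Questions}

The constants in our proof are large, and we have not tried to optimize them. For one binary form of degree $d$,
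Corollary~\ref{cor} places the maximal degree of a generator between $d-1$ and $Cd$, and the best value of $C$ remains
to be found. Our argument bounds the degrees of the generators without listing them. It does not decide whether
$R^\Delta$ has a finite SAGBI basis, a question raised in \cite{W}.

\begin{thebibliography}{99}

\bibitem{D} H. Derksen, \emph{Polynomial bounds for rings of invariants},
Proc. Amer. Math. Soc. \textbf{129} (2001), 955--963.

\bibitem{DK} H. Derksen and H. Kraft, \emph{Constructive invariant theory},
S\'emin. Congr. \textbf{2}, Soc. Math. France, 1997, 221--244.

\bibitem{DM} V. Drensky and L. Makar-Limanov, \emph{The conjecture of Nowicki on Weitzenb\"ock
derivations of polynomial algebras}, arXiv:0804.2933.

\bibitem{G} P. Gordan, \emph{Beweis, dass jede Covariante und Invariante einer bin\"aren Form eine ganze
Function mit numerischen Coefficienten einer endlichen Anzahl solcher Formen ist},
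J. Reine Angew. Math. \textbf{69} (1868), 323--354.

\bibitem{GY} J. H. Grace and A. Young, \emph{The Algebra of Invariants}, Cambridge University Press, 1903.

\bibitem{J} C. Jordan, \emph{M\'emoire sur les covariants des formes binaires},
J. Math. Pures Appl. (3) \textbf{2} (1876), 177--232; second memoir, ibid. \textbf{5} (1879), 345--378.

\bibitem{KP} H. Kraft and C. Procesi, \emph{Perpetuants: a lost treasure}, arXiv:1810.01131.

\bibitem{KW} H. Kraft and J. Weyman, \emph{Degree bounds for invariants and covariants of binary forms},
preprint, 1999.

\bibitem{L} J.-L. Lambert, \emph{Une borne pour les g\'en\'erateurs des solutions enti\`eres positives d'une
\'equation diophantienne lin\'eaire}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{305} (1987), 39--40.

\bibitem{LO} R. Lercier and M. Olive, \emph{Covariant algebra of the binary nonic and the binary decimic},
arXiv:1509.08749.

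\bibitem{N} A. Nowicki, \emph{Polynomial Derivations and Their Rings of Constants},
Uniwersytet Miko{\l}aja Kopernika, Toru\'n, 1994.

\bibitem{P} C. Procesi, \emph{Lie Groups: An Approach through Invariants and Representations}, Springer, 2007.

\bibitem{W} D. L. Wehlau, \emph{Weitzenb\"ock derivations of nilpotency 3}, arXiv:1011.0454.

\bibitem{We} R. Weitzenb\"ock, \emph{\"Uber die Invarianten von linearen Gruppen},
Acta Math. \textbf{58} (1932), 231--293.

\bibitem{Wy} H. Weyl, \emph{The Classical Groups}, Princeton University Press, 1939.

\end{thebibliography}
\end{document}
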